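# Perverse sheaves on the arc space of a singular variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a theory of perverse sheaves on the space of non-degenerate arcs of an arbitrary variety. It has Verdier duality, direct and inverse images, and a decomposition theorem. It contains a simple self-dual intersection complex whose stalks are those of the finite-dimensional formal models. Over a finite field, the IC function of Bouthier–Ngô–Sakellaridis is a trace of Frobenius on this complex. The objects are ordinary constructible complexes on each stratum, but they are glued differently from étale sheaves. An example shows that such a change is unavoidable.

## 1. Introduction

Let $X$ be an integral separated scheme of finite type and positive dimension over an algebraically closed field $k$. Let $\Lambda=\overline{\mathbb Q}_\ell$, with $\ell$ invertible in $k$. Write $LX$ for the arc space and $L^\bullet X$ for the open subscheme of arcs not contained in the singular locus.

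### What was known

Grinberg–Kazhdan [GK] and Drinfeld [Dr] proved that the formal neighbourhood of $\gamma\in L^\bullet X(k)$ has the form $\hat Y_y\times\hat{\mathbb A}^\infty$ with $Y$ of finite type. We call $(Y,y)$ a *formal model* at $\gamma$.

Bouthier, Ngô and Sakellaridis showed that two formal models become étale-locally isomorphic after multiplication by affine spaces [BNS, proof of Prop. 1.2]. Over a finite field this defines the *IC function* $\Phi_X(\gamma)$. It is the trace of Frobenius on the intersection complex of $Y$ at $y$, with each component normalized to begin in degree $0$. They asked for a theory of perverse sheaves on $L^\bullet X$ with an intersection complex giving this function. This is also the goal of [Ngô].

A construction announced by Bouthier and Kazhdan had a gap. The corrected paper [Bo] proves finiteness theorems for torsion étale sheaves and concludes that the desired perverse theory does not seem to exist. Sakellaridis and Wang [SW] compute $\Phi_X$ for many spherical varieties, and note that the definition of the intersection complex "remains conjectural, in the singular setting".

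Perverse sheaves were available in two special situations. One is that of placid spaces [BKV], which covers smooth $X$. The other is the semi-infinite flag manifold. There one uses perverse sheaves on Zastava spaces or Drinfeld compactifications that factorize with respect to an intersection complex [FM, ABBGM].

### Results

Call a scheme $V$ over $L^\bullet X$ *admissible* if it is quasi-compact, separated, and locally of finite presentation over $L^\bullet X$. Quasi-compact open subsets and their locally closed constructible subsets give examples. A morphism $V'\to V$ is *projective* if it factors through a closed embedding into some $\mathbb P^r\times V$.

**Theorem A.** *To every admissible $V$ one can attach, without choices, a stable $\infty$-category $\mathcal D(V)$. These categories satisfy Zariski descent, so $\mathcal D(L^\bullet X)$ is also defined. They have the following properties.*

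1. *$\mathcal D(V)$ has a bounded t-structure whose heart $\mathrm{Perv}(V)$ has finite length. It has a Verdier anti-equivalence $\mathbb D$ preserving the heart.*
2. *Every morphism $f$ of admissible schemes gives adjoint pairs $(f^*,f_*)$ and $(f_!,f^!)$, conjugate under $\mathbb D$. One has $f_!\simeq f_*$ for projective $f$. Complementary open and closed embeddings give a recollement.*
3. *If $V$ lies over $L(X^{\rm sm})$, then $\mathcal D(V)$ is the usual constructible category. In general, $V$ has a finite stratification with strata $S_{\rm red}\simeq S_0\times\mathbb A^\infty$, $S_0$ of finite type, on which $\mathcal D(S)$ is the usual category. The simple objects are the intermediate extensions of simple perverse sheaves on strata.*
4. *Every arc in $L^\bullet X(k)$ has a formal model $(Y,y)$ realized by a morphism $Y\times\mathbb A^\infty\to L^\bullet X$, along which objects restrict to ordinary constructible complexes. Restriction is t-exact and commutes with $\mathbb D$ and the operations in (2). The resulting stalk functors detect isomorphisms.*
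5. *There is a canonical self-dual object $\mathrm{IC}_V\in\mathrm{Perv}(V)$. The object $\mathrm{IC}=\mathrm{IC}_{L^\bullet X}$ is simple and is the intermediate extension of the constant sheaf on $L(X^{\rm sm})$. For every $\gamma$ and every formal model at $\gamma$,*
$$\mathrm{IC}_\gamma\simeq \mathrm{IC}_{Y,y}[-\dim_yY].$$
6. *Let $f:V'\to V$ be projective. Let $F$ be $\mathrm{IC}_{V'}$ or a simple object with finite monodromy. Then $f_*F$ is a direct sum of shifted simple objects and satisfies relative hard Lefschetz.*
7. *A smooth morphism $X'\to X$ functorially induces a t-exact functor $\mathcal D(L^\bullet X)\to\mathcal D(L^\bullet X')$, which commutes with $\mathbb D$ and preserves $\mathrm{IC}$.*

Now suppose that $X$ is defined over a finite field $\mathbb F$. Each $v\in\Lambda^\times$ gives a normalization of the Frobenius action on $\mathcal D$. An object $F$ with a Weil structure then has a trace function $t_F$, and $\mathrm{IC}$ has a canonical Weil structure.

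**Theorem B.**

1. *For $v=1$ one has $t_{\mathrm{IC}}=\Phi_X$. At arcs with an equidimensional formal model this holds for all $v$.*
2. *Let $v^2=|\mathbb F|^{-1}$. There is a canonical smooth positive measure $\mu$ on $L^\bullet X(\mathbb F)$ with the following property. For every admissible subscheme $V\subset L^\bullet X$ defined over $\mathbb F$ and all Weil objects $F,G$ on $V$,*
$$\operatorname{tr}\big(\mathrm{Fr},\mathrm{RHom}(F,\mathbb DG)^\vee\big)=\int_{V(\mathbb F)}t_F\,t_G\,d\mu .$$

For $F=G=\mathrm{IC}$, this is a non-equivariant form of the relation between $\mathrm{End}(\mathrm{IC})$ and the $L^2$-norm of the IC function anticipated in [SW, §1.2].

The last theorem explains how $\mathcal D$ is related to étale sheaves, and why étale sheaves do not suffice.

**Theorem C.**

1. *If our construction is carried out with $\mathbb F_\ell$-coefficients and ordinary pull-backs, it returns the category of constructible étale complexes on $V$.*
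2. *Let $X=\{x_1x_2=x_3x_4\}$ and $\gamma=(t,t,t,t)$. Then $\mathrm{IC}_\gamma=\Lambda^2$. But let $P$ be an $\ell$-adic complex near $\gamma$, equal to $\Lambda$ on $L(X^{\rm sm})$, whose $!$-restriction to the complement lies in degrees $\geq1$. Then $\dim H^0(P_\gamma)\le1$.*
3. *For this $X$, there is no morphism $\phi:Y\to LX$, with $Y$ of finite type and image containing $(t^2,t^2,t^2,t^2)$, such that $(Y,y)$ is a formal model at $\phi(y)$ for every $y\in Y(k)$.*

Part (3) shows that the slice theorem [Ngô, Thm. 1.3] is false as stated. The underlying difficulty is pointed out in the introduction of [Bo]. Theorem A(4) is the replacement.

### Method

We cover the arc space by a variant of Drinfeld's schemes [Dr, §3]. They parametrize an arc together with finitely many auxiliary arcs. The fibres of this cover are singular, so ordinary pull-back does not commute with duality. We descend instead along a pull-back twisted by the intersection complex of the fibres.

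The resulting descent datum is a factorization structure, an idea taken from [FM]. The analogy between these schemes and Zastava spaces is Drinfeld's. The main new point is that, for any variety, the category so obtained does not depend on the cover (Proposition 4.2). It is therefore intrinsic and local on the arc space.

## 2. Intersection pull-back

Schemes of finite type are assumed separated. For such a scheme, $D(Y)$ denotes the stable $\infty$-category $D^b_c(Y,\Lambda)$ with its perverse t-structure. We write $\mathrm{IC}_Y$ for the direct sum of the perverse intersection complexes of the irreducible components. Tate twists are ignored until §5.

We use smooth base change and the Künneth formulas: $\boxtimes$ is t-exact and commutes with $f^*,f_*,f_!,f^!$ and $\mathbb D$ [BBD, §4.2].

### 2.1. Product-like morphisms

Call a morphism $g:Y'\to Y$ of finite type schemes *product-like* if it has a *presentation*, meaning a smooth $Y$-morphism $s:Y'\to W\times Y$ with $W$ of finite type. This class contains the smooth morphisms and all morphisms to $\operatorname{Spec}k$. It is stable under composition and base change. Put
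$$K_s=s^*(\mathrm{IC}_W\boxtimes\Lambda)[\dim s].$$

Call an open subset of $Y'$ *big* if it is dense in every fibre of $g$. The preimage of the smooth locus of $W_{\rm red}$ is big. On it, $K_s=\Lambda[r]$, where $r$ is the locally constant fibre dimension of $g$.

**Lemma 2.1.** *Let $s,s'$ be presentations of $g$ and let $O$ be big. Then restriction*
$$\mathrm{Ext}^m(K_s,K_{s'})\to\mathrm{Ext}^m(K_s|_O,K_{s'}|_O)$$
*is bijective for $m\le0$.*

*Proof.* Let $N=Y'\setminus O$. Stratify $Y$ by smooth connected subschemes $\sigma:S\to Y$ such that $\sigma^!\Lambda$ has lisse cohomology sheaves. These lie in degrees $\ge0$. The fibre of the restriction map on $\mathrm{RHom}$ is a finite extension of the complexes $\mathrm{RHom}(\iota^*K_s,\iota^!K_{s'})$, where $\iota:N\times_YS\to Y'$.

The $*$-restriction of $K_s$ to $Y'_S=Y'\times_YS$ is $\mathrm{IC}_{Y'_S}[-\dim S]$. By Künneth, the $!$-restriction of $K_{s'}$ is $\mathrm{IC}_{Y'_S}[-\dim S]\otimes g^*\sigma^!\Lambda$. Since $N\times_YS$ is nowhere dense in $Y'_S$,
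$$\iota^*K_s\in{}^pD^{\le\dim S-1},\qquad \iota^!K_{s'}\in{}^pD^{\ge\dim S+1}.$$
So the fibre lies in degrees $\ge2$. ∎

Thus $K_s$, with its identification with $\Lambda[r]$ on a big open set, is independent of $s$ up to unique isomorphism. Call it $K_g$. It commutes with base change and has no negative self-extensions. Define the *intersection pull-back*
$$g^\dagger F=g^*F\otimes K_g .$$
For smooth $g$ this is $g^*F[\dim g]$. For the projection $W\times Y\to Y$ it is $\mathrm{IC}_W\boxtimes F$.

Regard $\Lambda[r]$ as $\Lambda[1]^{\otimes r}$. For composable product-like morphisms $g,h$, Künneth and Lemma 2.1 give a unique isomorphism
$$h^*K_g\otimes K_h\simeq K_{gh}\tag{1}$$
extending $\Lambda[r]\otimes\Lambda[r']=\Lambda[r+r']$. By uniqueness these isomorphisms are associative and unital.

**Proposition 2.2.**

(a) *Consider the category of arrows $T\to Y$ of finite type schemes, whose morphisms are commutative squares $(h:T'\to T,\ g:Y'\to Y)$ with $g$ product-like. Then*
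$$(T\to Y)\mapsto D(T),\qquad (h,g)\mapsto h^*(-)\otimes K_g|_{T'}$$
*is a contravariant functor to stable $\infty$-categories. It gives $h^\dagger$ on cartesian squares and $h^*$ when $g=\mathrm{id}$.*

(b) *The functor $g^\dagger$ is t-exact and sends $\mathrm{IC}_Y$ to $\mathrm{IC}_{Y'}$. For any $f:T\to Y$, the base change map $g^\dagger f_*\to f'_*g'^\dagger$ is invertible.*

(c) *Verdier duality is a natural anti-equivalence of the functor $Y\mapsto D(Y)$, $g\mapsto g^\dagger$. This structure is compatible with direct image along closed embeddings.*

*Proof.* (a) A $D(Y)$-linear functor $D(Y)\to D(Y')$ over $g^*$ is the same as an object $K\in D(Y')$. So the pairs $(g,K)$ are the morphisms of an $\infty$-category. Those isomorphic to some $(g,K_g)$ form a subcategory. Its mapping spaces are $1$-truncated, because $\mathrm{Ext}^{<0}(K_g,K_g)=0$. Hence the associative isomorphisms (1) already define a functor $g\mapsto(g,K_g)$. Now extend scalars along $D(Y)\to D(T)$.

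(b) We have $g^\dagger\simeq s^*(\mathrm{IC}_W\boxtimes-)[\dim s]$. Apply Künneth and smooth base change.

(c) Let $\omega_g=g^!\Lambda$. On a big open set, the fundamental classes of the reduced fibres identify $\omega_g$ with $\Lambda[2r]$. There, pair $K_g$ with itself by the $r$-th tensor power of the pairing $\Lambda[1]\otimes\Lambda[1]\to\Lambda[2]$.

By Künneth, $\mathcal Hom(K_g,\omega_g)\simeq K_g$. So Lemma 2.1 extends this pairing uniquely to a perfect pairing $K_g\otimes K_g\to\omega_g$. By uniqueness it is compatible with (1) and with base change. The maps
$$g^\dagger F\otimes g^\dagger\mathbb DF\to g^*\omega_Y\otimes\omega_g\to\omega_{Y'}$$
therefore give morphisms $g^\dagger\mathbb D\to\mathbb Dg^\dagger$ compatible with composition and with closed direct images. They are isomorphisms by Künneth.

This proves (c) for the abelian categories $\mathrm{Perv}(Y)$. By Beilinson's theorem [Be], $D(Y)=D^b(\mathrm{Perv}(Y))$. By the universal property of $D^b$ [BCKW, §7.4], t-exact functors between such $\infty$-categories are equivalent, by restriction, to exact functors between their hearts. So (c) follows with all higher coherences. ∎

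The pairing on $\Lambda[r]$ is $(-1)^r$-symmetric, so the biduality isomorphism commutes with $g^\dagger$ only up to this sign. We use only that $\mathbb D$ is an anti-equivalence.

### 2.2. Tame schemes

Call a scheme $Z$ *tame* if $Z\simeq Y\times\mathbb A^I$ with $Y$ of finite type and $I$ countable. Call the projection $Z\to Y$ a *model*. The schemes $Y\times\mathbb A^J$, for $J\subset I$ finite, are again models. Every morphism from $Z$ to a finite type scheme factors through one of them. So the models of $Z$ form a cofiltered system.

A morphism $Z'\to Z$ of tame schemes is called *smooth* (respectively *product-like*) if, for each model $Y$ of $Z$, it induces a morphism $Y'\to Y$ with that property on some model of $Z'$. The following argument is that of [Ngô, Prop. 3.14].

**Lemma 2.3.** *Suppose $Z'\to Z$ has the lifting property for surjections $A\to\bar A$ of local Artinian $k$-algebras with residue field $k$. Then every induced morphism $Y'\to Y$ of models is smooth.*

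*Proof.* Take compatible points $\bar y'\in Y'(\bar A)$ and $y\in Y(A)$. Lift $\bar y'$ to $\bar z'\in Z'(\bar A)$. Since $Z=Y\times\mathbb A^I$, the image of $\bar z'$ lifts to a point $z\in Z(A)$ above $y$. Lift the pair $(\bar z',z)$ to $Z'(A)$ and project to $Y'$. ∎

In particular, the transition maps between models of $Z$ are smooth. Define
$$D(Z)=\varinjlim_Y D(Y),$$
the colimit being taken along $\dagger$. This is the *usual* constructible category of $Z$, with its usual perverse t-structure. It depends only on $Z_{\rm red}$. The functors $D(Y)\to D(Y\times\mathbb A^J)$ are fully faithful and preserve simple perverse sheaves. Hence the heart has finite length. For a disjoint union of tame schemes, we take the product of the categories.

A separated finitely presented $Z$-scheme $T$ descends to a model of $Z$, so it is tame. Passing to colimits, Proposition 2.2 holds for tame schemes and such arrows $T\to Z$.

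## 3. Atlases of the arc space

### 3.1. Charts

A *chart* is a pair $c=(U,\xi)$, with $U$ affine of finite type and $\xi\in\mathcal O(U)$, for which there exist:

* a closed embedding $U\subset\mathbb A^n_x\times\mathbb A^l_y$,
* polynomials $\varphi=(\varphi_1,\dots,\varphi_l)$ vanishing on $U$,
* a polynomial lift of $\xi$ divisible by $\det(\partial\varphi/\partial y)$,

such that the schemes $U$ and $\{\varphi=0\}$ coincide where $\xi\ne0$. Then $x$ is étale on $U_\xi=\{\xi\neq0\}$. These auxiliary data are not part of the chart. Let $L_c\subset LU$ be the open subscheme of arcs on which $\xi$ is not identically zero.

**Lemma 3.1.** *Let $U$ be affine and let $x:U\to\mathbb A^n$ be étale on $U_\xi$. Then $(U,\xi^N)$ is a chart for some $N\geq1$.*

*Proof.* Extend $x$ to a closed embedding $(x,y)$, with ideal $I$. By étaleness, $(I/I^2)_\xi$ maps isomorphically to the free module on the $dy_j$. Choose $\varphi_i\in I$ giving a basis.

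By Nakayama's lemma there is a polynomial $h$ with $hI\subset(\varphi)$ and $h\equiv\xi^a\bmod I$ for some $a\ge1$. Then $\{\varphi=0,\ h\ne0\}=U_\xi$. The determinant $\delta=\det(\partial\varphi/\partial y)$ is invertible on this scheme. Hence $h^b\equiv\delta h'\bmod(\varphi)$ for some $b\ge1$ and some polynomial $h'$. Take $\delta h'$ as the lift of $\xi^{ab}$. ∎

A *chart of $X$* is a chart with $U$ open in $X$. By the lemma, the corresponding sets $L_c$ cover $L^\bullet X$. Moreover, two charts of $X$ have a common refinement $c=(U_1\cap U_2,(\xi_1\xi_2)^N)$ with $L_c=L_{c_1}\cap L_{c_2}$.

### 3.2. The atlas of a chart

For a monic polynomial $p\in R[t]$, put $\hat R_p=\varprojlim R[t]/p^N$. Each element has a unique expansion $\sum a_ip^i$ with $\deg a_i<\deg p$. So all divisors of powers of $p$ are non-zero-divisors. Define
$$Z_d(R)=\{(q,\gamma):\ q\in R[t]\text{ monic of degree }d,\ \ \gamma\in U(\hat R_{tq}),\ \ \xi(\gamma)\in q\,\hat R_{tq}^\times\}.$$
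Define $Z_d^+$ in the same way with $\hat R_q$ in place of $\hat R_{tq}$. Let $Z_d^\circ\subset Z_d^+$ be the locus where $q(0)$ is invertible. Write $Z,Z^+,Z^\circ$ for the disjoint unions over $d\geq0$. The scheme $Z_0^\circ$ is a single point, denoted $\varnothing$.

The homomorphism $\hat R_{tq}\to R[[t]]$ gives a morphism $\rho:Z\to L_c$, which we call the *atlas*. The next lemma is a variant of the main proposition of [Dr, §3].

**Lemma 3.2.** *The functors $Z_d$, $Z_d^+$ and $Z_d^\circ$ are tame schemes.*

*Proof.* Let $p=tq$ or $p=q$, according to the case. The ideal of $U$ is killed by a power of $\xi$ modulo $(\varphi)$, and $\xi(\gamma)$ is a non-zero-divisor. So we may replace the condition $\gamma\in U(\hat R_p)$ by $\varphi(\gamma)=0$. Put $J=\partial\varphi/\partial y$, and choose a polynomial matrix $J'$ with $JJ'=J'J=\xi$.

Write $\gamma=(x,\bar y+p^2w)$ with $\deg\bar y<2\deg p$. The condition $\xi(\gamma)\in q\hat R_p^\times$ depends only on $\gamma\bmod p^2$. Assume it, and write $\xi(x,\bar y)=qu$. With $J'$ evaluated at $(x,\bar y)$, Taylor's formula gives
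$$J'\varphi(x,\bar y+p^2w)=J'\varphi(x,\bar y)+qp^2\big(uw+pH(w)\big),$$
where $H$ is a polynomial map with coefficients in $\hat R_p$.

The matrix $J'$ is injective on $\hat R_p^{\,l}$. The map $w\mapsto uw+pH(w)$ is bijective by successive approximation. So $\varphi(\gamma)=0$ has a solution $w$ if and only if $qp^2$ divides $J'\varphi(x,\bar y)$, and the solution is unique.

The remaining conditions involve only $(q,\ x\bmod p^3,\ \bar y)$, and they define a scheme of finite type. The higher $p$-adic digits of $x$ are free. ∎

**Lemma 3.3.** *Let $z=(q,\gamma)\in Z(k)$. For each root $a$ of $tq$, let $\gamma_a\in U(k[[t-a]])$ be the corresponding component of $\gamma$. The formal neighbourhood of $z$ is the product of the formal neighbourhoods of the arcs $\gamma_a$. The same holds for $Z^+$, using the roots of $q$.*

*Proof.* Let $A$ be local, with residue field $k$ and nilpotent maximal ideal. Any deformation $\tilde q$ of $q$ over $A$ factors uniquely as $\prod_a\tilde q_a$, where $\tilde q_a$ deforms a power of $t-a$. Moreover $\hat A_{t\tilde q}=\prod_aA[[t-a]]$, independently of $\tilde q$. For deformations $\tilde\gamma_a$, the condition on $\xi$ says that $\tilde q_a$ is the Weierstrass polynomial of $\xi(\tilde\gamma_a)$. This polynomial exists and is unique. ∎

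An arc $\gamma\in L_c(k)$ with $\operatorname{ord}\xi(\gamma)=e$ has the canonical lift $z_\gamma=(t^e,\gamma)\in Z_e(k)$. By the lemma, $\rho$ is an isomorphism on formal neighbourhoods at $z_\gamma$. So every model of $Z_e$ is a formal model at $\gamma$.

**Lemma 3.4.** *Let $m\in R[t]$ be a monic divisor of a power of $p$, and let $\alpha\in\hat R_p$ divide $m$. Then $\alpha$ is a unit times a unique monic divisor $q$ of $m$, of locally constant degree.*

*Proof.* Write $m=\alpha\beta$ and $P=\hat R_p/m=R[t]/m$. Since $\alpha$ and $\beta$ are non-zero-divisors,
$$\cdots\xrightarrow{\alpha}P\xrightarrow{\beta}P\xrightarrow{\alpha}P$$
is a resolution of $P/\alpha$ by finite free $R$-modules. For the same reason it remains a resolution after any base change. So $P/\alpha$ is finite projective. Being a quotient of $R[t]$, it equals $R[t]/q$, where $q$ is the characteristic polynomial of $t$. Hence $(\alpha)=(q)$, and this determines $q$. ∎

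A *morphism of charts* $(U',\xi')\to(U,\xi)$ is a smooth morphism $\pi:U'\to U$ such that $\pi^*\xi$ divides a power of $\xi'$. Refinements are examples. Given $(q',\gamma')\in Z'(R)$, apply Lemma 3.4 to $\xi(\pi\gamma')$ to obtain $q$, and restrict $\pi\gamma'$ to $\hat R_{tq}$. This functorially defines $Z'\to Z$, compatibly with $\rho$. It likewise defines $Z'^\circ\to Z^\circ$.

**Lemma 3.5.** *The morphisms $Z'\to Z$ and $Z'^\circ\to Z^\circ$ are smooth. So is the restriction morphism $Z\to Z^+$.*

*Proof.* By Lemma 3.3, on formal neighbourhoods these maps compose some arcs with a smooth morphism and forget the others. On a forgotten arc, $\xi$ is a unit, so that arc lies in a smooth scheme. Both operations have the lifting property. Apply Lemma 2.3. ∎

### 3.3. The simplicial atlas

Let $z_1=(q_1,\gamma_1)\in Z^\circ$ and $z=(q,\gamma)\in Z$, with $q_1$ and $q$ coprime. Then $\hat R_{tq_1q}=\hat R_{q_1}\times\hat R_{tq}$, and we put
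$$z_1+z=(q_1q,(\gamma_1,\gamma))\in Z.$$
Points of $Z^\circ$ are added in the same way. Addition is associative, commutes with morphisms of charts, and satisfies $\rho(z_1+z)=\rho(z)$. It is étale, being a base change of the multiplication of coprime monic polynomials.

Let $B_m\subset(Z^\circ)^m\times Z$ be the open subscheme of tuples $(z_1,\dots,z_m;z)$ whose polynomials are pairwise coprime. The $B_m$ form a simplicial scheme over $L_c$:

* the face $d_0$ forgets $z_1$;
* the other faces add two adjacent entries;
* the degeneracies insert $\varnothing$.

The face $d_0$ is an open embedding followed by a projection. All other faces and all degeneracies are étale. So every structure map is product-like.

## 4. Construction and proof of Theorem A

### 4.1. The category attached to a chart

Let $c$ be a chart of $X$, and let $V$ be admissible and lie over $L_c$. A subscript $V$ denotes base change along $V\to L_c$. Define
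$$\mathcal D_c(V)=\varprojlim_{[m]\in\Delta}D(B_{m,V}),$$
with the limit taken along intersection pull-backs.

The restriction $\mathcal D_c(V)\to D(Z_V)$ is conservative. Proposition 2.2 provides the following structures, all computed termwise.

* A t-structure and an anti-equivalence $\mathbb D$.
* Functors $f^*$, obtained by applying (a) to the arrows $B_{m,V}\to B_m$.
* Right adjoints $f_*$, by the base change property (b) and [HA, Cor. 4.7.4.18].
* A self-dual perverse object $\mathrm{IC}_V$, the intersection pull-back of $\Lambda$ along $B_{\bullet,V}\to\operatorname{Spec}k$.
* A tensor action of $D(P)$ whenever $V$ maps to a finite type scheme $P$, since all transition functors are then $D(P)$-linear.

Concretely, an object of the heart is a perverse sheaf $F$ on $Z_V$ with an associative unital isomorphism $\mathrm{add}^*F\simeq\mathrm{IC}_{Z^\circ}\boxtimes F$ over the coprime locus.

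The functor $\mathcal D_c$ satisfies Zariski descent, because $D$ does and finite limits commute with filtered colimits. Let $i,j$ be complementary closed and open embeddings. The fibre of $F\to j_*j^*F$ lies in the image of $i_*$, as one checks on $Z_V$. So, given a finite stratification, every object is a finite extension of direct images from strata.

### 4.2. Strata

The function $\operatorname{ord}\xi$ takes finitely many values on $V$. Its level sets stratify $V$ by admissible subschemes.

**Proposition 4.1.** *Suppose that $\operatorname{ord}\xi=e$ everywhere on $V$. Then $V_{\rm red}=(Z_{e,V})_{\rm red}$ is tame, and restriction is a t-exact equivalence*
$$\mathcal D_c(V)\simeq D(Z_{e,V})=D(V_{\rm red}).$$
*On the atlas, its inverse is $G\mapsto\mathrm{IC}_{Z^\circ}\boxtimes G$.*

*Proof.* At a point of $V$ with values in a reduced ring, $\xi(\gamma)$ is $t^e$ times a unit. Its only lift to $Z_e$ has $q=t^e$. This proves the first assertion.

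At a field-valued point of $Z_V$, the polynomial $q$ is uniquely $t^eq_1$ with $q_1(0)\ne0$. So addition $Z^\circ\times Z_{e,V}\to Z_V$ is everywhere defined, étale, and bijective on field-valued points. It is therefore an isomorphism.

Consequently $B_{m,V}=E_m\times Z_{e,V}$, where $E_m\subset(Z^\circ)^{m+1}$ is the pairwise coprime locus. The augmented simplicial scheme $E_\bullet\to\operatorname{Spec}k$ has the extra degeneracy
$$(z_1,\dots,z_m;z)\mapsto(z_1,\dots,z_m,z;\varnothing).$$
This is an open and closed embedding, hence product-like. So $B_{\bullet,V}\to Z_{e,V}$ is a split augmented simplicial object in the category on which $\dagger$ is a functor. Any contravariant functor takes it to a limit diagram [HTT, Lemma 6.1.3.16]. ∎

### 4.3. Independence of the chart

**Proposition 4.2.** *Let $c'$ refine $c$, and let $V$ lie over $L_{c'}$. Intersection pull-back along $B'_{\bullet,V}\to B_{\bullet,V}$ is an equivalence $\Psi:\mathcal D_c(V)\to\mathcal D_{c'}(V)$.*

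*Proof.* The functor exists by Lemma 3.5. By Proposition 2.2 it commutes with all $f^*$ and $f_*$.

Stratify $V$ by subschemes $\iota:S\to V$ on which $\operatorname{ord}\xi=e$ and $\operatorname{ord}\xi'=e'$ are both constant. The morphism $Z'_{e',S}\to Z_{e,S}$ induces the identity of $S_{\rm red}$. By Proposition 4.1, $\Psi$ is an equivalence for $S$. Hence
$$\mathrm{RHom}(F,\iota_*G)=\mathrm{RHom}(\iota^*F,G)\xrightarrow{\ \sim\ }\mathrm{RHom}(\iota^*\Psi F,\Psi G)=\mathrm{RHom}(\Psi F,\Psi\iota_*G).$$
The objects $\iota_*G$ generate both categories under finite extensions. So $\Psi$ is fully faithful, and then essentially surjective. ∎

Call $V$ *small* if it lies over some $L_c$. The charts with this property form a cofiltered system. Define
$$\mathcal D(V)=\varinjlim_c\mathcal D_c(V).$$
This involves no choices, and by Proposition 4.2 it is computed by any single chart. It is a Zariski sheaf on small schemes. Every admissible scheme has a finite cover by small open subschemes. So $\mathcal D$ extends uniquely to a Zariski sheaf on all admissible schemes.

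The structures of §4.1 commute with refinement and with restriction to open subschemes, by Proposition 2.2. Hence they glue.

### 4.4. Proof of (1)–(4) and (7)

Put $f_!=\mathbb Df_*\mathbb D^{-1}$ and $f^!=\mathbb Df^*\mathbb D^{-1}$. On atlases these are the usual functors. By Proposition 2.2(c), $j^!=j^*$ for open embeddings and $i_!=i_*$ for closed embeddings. The recollement axioms can now be checked on atlases, where they are standard.

Let $\pi:\mathbb P^r\times V\to V$ be the projection. To treat projective morphisms we may enlarge $r$, so assume that $r$ is even. Then $\pi^*[r]=\pi^\dagger$ with no Koszul signs, and so $\pi^!\simeq\pi^*[2r]$. The trace
$$\pi_*\pi^*F[2r]=F\otimes R\Gamma(\mathbb P^r,\Lambda)[2r]\to F$$
exhibits $\pi^*[2r]$ as the right adjoint of $\pi_*$, since it does so termwise. Thus $\pi_!\simeq\pi_*$, which proves (2).

The t-structure is glued from those of the strata, because this is true on atlases. Each $V$ has a finite stratification by small subschemes as in Proposition 4.1. Boundedness, finite length and the description of the simple objects now follow from the recollement formalism [BBD, §1.4].

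The smooth locus of $X$ is covered by charts $(U,1)$. For these, $Z^\circ$ is a point and $Z=LU$, so $\mathcal D(V)=D(V)$. This proves (1) and (3).

The restriction functor in (4) is $\mathcal D_c(V)\to D(Z_{e,V})$. To define stalks, let $w\in V(k)$ lie over $\gamma$. Choose a model $Y$ of $Z_e$ over which $Z_{e,V}$ and $F$ descend, say to $T$ and $F_T$. Let $y\in Y$ and $\bar w\in T$ be the images of $z_\gamma$ and $(z_\gamma,w)$. Put
$$F_w=(F_T)_{\bar w}[-\dim_yY].\tag{2}$$
Refining the model or the chart replaces $Y$ by a smooth $Y$-scheme of some relative dimension $r$. This shifts the stalk of $F_T$ by $r$ and increases $\dim_yY$ by $r$. So (2) is well defined. Stalks detect isomorphisms by Proposition 4.1.

For (7), let $\pi:X'\to X$ be smooth, and let $(U',\xi')$ and $(U,\xi)$ be charts of $X'$ and $X$. For suitable $N$, the pair $(U'\cap\pi^{-1}U,(\xi'\,\pi^*\xi)^N)$ is a chart mapping to both. Lemma 3.5 gives smooth morphisms of simplicial atlases, functorially. Take intersection pull-backs and glue.

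### 4.5. Proof of (5)

On each model of the atlas, $\mathrm{IC}_V$ is the ordinary intersection complex. So the stalk formula follows from (2) and Lemma 3.3. It holds for every formal model by the result of [BNS] recalled in §1.

We claim that the locus $q(0)\ne0$ is dense in the models of $Z_d$. The additive group acts on $Z_d^+$ by translating $t$. A general translate of any $k$-point satisfies $q(0)\ne0$. This proves the claim for $Z_d^+$. It follows for $Z_d$ because $Z_d\to Z_d^+$ is smooth.

Let $V\subset L_c$ be nonempty, quasi-compact and open, and put $V_0=V\cap L(U_\xi)$. The preimage of $V_0$ in $Z_V$ is the locus $q(0)\neq0$. By the claim, $\mathrm{IC}_V$ has no nonzero subobject or quotient supported off $V_0$. So it is the intermediate extension of its restriction to $V_0$, and also of its restriction to $V\cap L(X^{\rm sm})$. These restrictions are constant.

Since $L(X^{\rm sm})$ is irreducible, the constant sheaf on $V_0$ is simple, and hence so is $\mathrm{IC}_V$. Any two such sets $V$ meet, so $\mathrm{IC}$ is simple on $L^\bullet X$.

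### 4.6. Proof of (6)

On models of the atlas, $F$ is a direct sum of intersection complexes with finite monodromy. For a simple object $F=\iota_{!*}G$ this holds because its restriction to the atlas is $\iota_{!*}(\mathrm{IC}_{Z^\circ}\boxtimes G)$.

The class $c_1(\mathcal O(1))$ acts on $F$ through the action of $D(\mathbb P^r)$. It gives a morphism $\eta:f_*F\to f_*F[2]$. Apply the decomposition and relative hard Lefschetz theorems [BBD, §§5.4, 6.2] on the models. They show that
$$\eta^m:{}^pH^{-m}f_*F\to{}^pH^mf_*F$$
is an isomorphism, and that each ${}^pH^mf_*F$ is semisimple on atlases. Deligne's criterion [De] then gives $f_*F\simeq\bigoplus_m{}^pH^m(f_*F)[-m]$.

It remains to show that an object $P\in\mathrm{Perv}(V)$ which is semisimple on atlases is semisimple. For a single stratum this is Proposition 4.1. In general, let $i$ be a closed stratum with complement $j$. The map ${}^pH^0i^!P\to{}^pH^0i^*P$ is invertible on atlases, hence invertible. Therefore
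$$P\simeq i_*\,{}^pH^0i^*P\ \oplus\ j_{!*}j^*P.$$
Induction on the number of strata finishes the proof of Theorem A. ∎

## 5. Traces of Frobenius

Let $X$ and $V$ be defined over $\mathbb F$, and use charts and models defined over $\mathbb F$. Let geometric Frobenius act on $\Lambda[1]$ by $-v$, so that its alternating trace is $v$. By Lemma 2.1 this determines Weil structures on the kernels $K_g$, compatible with (1).

We obtain an autoequivalence $\mathrm{Fr}_v^*$ of $\mathcal D(V)$ commuting with $f^*$ and $f_*$. A *Weil object* is an object $F$ with an isomorphism $\mathrm{Fr}_v^*F\simeq F$. The object $\mathrm{IC}_V$ is a Weil object by construction. In the notation of (2), put
$$t_F(w)=v^{-\dim_yY}\operatorname{tr}\big(\mathrm{Fr},(F_T)_{\bar w}\big),\qquad w\in V(\mathbb F).$$
This is well defined for the same reason as (2). The normalizing factor depends only on the image of $w$ in $L^\bullet X$. So $f^*$ corresponds to pull-back of functions. By Grothendieck's trace formula, $f_*$ for proper $f$ corresponds to summation over fibres.

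**Proof of Theorem B.** (1) Let $\Phi^{(r)}(\gamma)$ be the contribution of the $r$-dimensional components of $Y$ to $\Phi_X(\gamma)$. By construction,
$$t_{\mathrm{IC}}(\gamma)=\sum_r v^{\,r-\dim_yY}\,\Phi^{(r)}(\gamma).$$
Both assertions follow.

(2) When $v^2=|\mathbb F|^{-1}$, the pairing $\Lambda[1]\otimes\Lambda[1]\to\Lambda[2](1)$ respects Frobenius. So $\mathbb D$ acts on Weil objects, and on models it is the usual duality.

Fix a chart $c$ with coordinates $x$. For $N\ge3$, let $Y_N$ be the model of $Z_e$ from Lemma 3.2 that records $x\bmod p^N$. Consider a point $y\in Y_N(\mathbb F)$ with $q=t^e$. The map $x$ sends the set of arcs above $y$ bijectively onto a coset of $t^{N(e+1)}\mathbb F[[t]]^n$. On this set define
$$\mu_c=|\mathbb F|^{\,nN(e+1)-\dim_yY_N}\,|dx_1\wedge\dots\wedge dx_n|.$$
This is independent of $N$, and it gives the set mass $|\mathbb F|^{-\dim_yY_N}=v^{2\dim_yY_N}$.

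We first prove the formula with $\mu_c$, for $V\subset L_c$. Both sides are additive over strata, by recollement and the identity $i^!\mathbb D=\mathbb Di^*$. So assume that $\operatorname{ord}\xi=e$ on $V$. For large $N$, the scheme $Z_{e,V}$ and the objects $F,G$ descend to a subscheme $T\subset Y_N$. By Proposition 4.1,
$$\mathrm{RHom}(F,\mathbb DG)^\vee=R\Gamma_c(T,F_T\otimes G_T).$$
By Grothendieck's formula its trace is
$$\sum_{y\in T(\mathbb F)}v^{2\dim_yY_N}\,t_F(y)\,t_G(y)=\int_{V(\mathbb F)}t_F\,t_G\,d\mu_c .$$

Now apply this with $V$ a sufficiently small fibre over a point of $Y_N$, and with constant objects normalized so that $t_F=t_G=1$. The left side of the formula in Theorem B does not depend on the chart. So the measures $\mu_c$ agree on overlaps and define $\mu$. The formula for general $V$ follows by additivity. ∎

### An application to Hecke operators

Only the translation argument in §4.5 uses that the equations of $X$ have constant coefficients. Everything else holds, with the same proofs, for separated $k[t]$-schemes of finite type. Arcs are then formal sections at $t=0$, and smoothness is taken relative to $\mathbb A^1$. This includes spaces of loops with bounded poles.

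**Corollary 5.1.** *Let a split reductive group $G$ over $\mathbb F$ act on an affine variety $X$. Let $h_\lambda$ be the IC function of an affine Schubert variety $\overline{\mathrm{Gr}}_\lambda$. On every quasi-compact open set of non-degenerate loops with bounded poles, the Hecke translate*
$$x\mapsto\sum_{g\in\overline{\mathrm{Gr}}_\lambda(\mathbb F)}h_\lambda(g)\,\Phi_X(g^{-1}x)$$
*is the trace function, for $v=1$, of an object that is geometrically a direct sum of shifted simple perverse sheaves. Here $\Phi_X$ is extended by zero.*

*Proof.* Embed $X$ equivariantly in a representation $E$. Choose $b$ with $t^bE[[t]]\subset gE[[t]]\subset t^{-b}E[[t]]$ for all $g\in\overline{\mathrm{Gr}}_\lambda$. We take the pole bound to be any such $b$. The scheme $L_b$ of loops of $X$ lying in $t^{-b}E[[t]]$ is the arc space of a $k[t]$-scheme.

The condition $x\in gE[[t]]$ defines a finitely presented closed subscheme $H\subset\overline{\mathrm{Gr}}_\lambda\times L_b$. Locally over $\overline{\mathrm{Gr}}_\lambda$, it is a product with $LX$. By Lemma 3.3 and [BNS, Prop. 1.2], the trace of $\mathrm{IC}_H$ at $(g,x)$ is $h_\lambda(g)\Phi_X(g^{-1}x)$. Apply Theorem A(6) to $H\to L_b$. ∎

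## 6. Comparison with étale sheaves: proof of Theorem C

We use the Fujiwara–Gabber theorem in the non-noetherian form of [BM, Cor. 1.18(2)]. If a ring $A$ is henselian along a finitely generated ideal $I$, then $I$-adic completion does not change the cohomology of torsion sheaves on $\operatorname{Spec}A\setminus V(I)$.

**Proof of (1).** We may assume that $V$ is small. Put $\mathcal E(V)=\varprojlim_mD^b_c(B_{m,V},\mathbb F_\ell)$, along ordinary pull-backs. As before, direct images are computed termwise, and the proof of Proposition 4.1 applies. We show that $\rho^*:D^b_c(V,\mathbb F_\ell)\to\mathcal E(V)$ is an equivalence by induction on the number of strata.

Let $e$ be the maximum of $\operatorname{ord}\xi$ on $V$. The corresponding closed stratum $S$ is defined by the ideal $I$ generated by the first $e$ coefficients of $\xi(\gamma)$. Let $j$ be its complement. By the argument of Proposition 4.2, it suffices to show, for constructible $G$, that $j_*G$ is constructible and that
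$$\rho^*j_*G\to j_*\rho^*G\tag{3}$$
is invertible on $Z_V$.

Consider an $R$-point of $V$ for which $IR$ is nilpotent. By Weierstrass preparation [Ngô, Props. 3.3 and 3.6], $\xi(\gamma)$ is uniquely $qu$ with $u$ a unit and $q$ monic and congruent to $t^e$ modulo nilpotents. For such $q$ one has $\hat R_{tq}=R[[t]]$. So the point lifts uniquely to $Z_{e,V}$.

Thus $Z_{e,V}\to V$ is an isomorphism modulo every power of $I$. The strict henselizations of these two schemes at a point of $S$ therefore have the same $I$-adic completion. The Fujiwara–Gabber theorem shows that (3) is invertible on $Z_{e,V}$. Since $Z_{e,V}$ is tame, it also shows that $j_*G$ is constructible.

Every point of $Z_V$ over $S$ lies in the image of the étale addition map from an open subscheme of $Z^\circ\times Z_{e,V}$. By Künneth, (3) is invertible at these points too.

**Proof of (2).** Use the chart $(X,x_1x_2)$. By Lemma 3.4, a point of $Z$ has $x_i=q_iu_i$, with $q_i$ monic and $u_i$ a unit. The equations become $q_1q_2=q_3q_4=q$ and $u_1u_2=u_3u_4$. So $Z$ is smooth over
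$$M=\{(q_1,q_2,q_3,q_4)\text{ monic}:\ q_1q_2=q_3q_4\},$$
and $M$ provides formal models.

Let $V$ be the open set where $\operatorname{ord}x_i\le1$ for all $i$. Its closed stratum $e=2$ consists exactly of its arcs through the vertex of $X$. So the complement is $j:V\cap L(X^{\rm sm})\to V$.

Near $\gamma$ write $q_i=t-a_i$. Then $M$ is the locus $\{a_1,a_2\}=\{a_3,a_4\}$. It is a union of two planes meeting along the line $a_1=a_2=a_3=a_4$. Hence $\mathrm{IC}_\gamma=\Lambda^2$.

The closed stratum pulls back to the origin of $M$ alone. Removing the origin leaves $M$ locally connected. By (3), the corresponding open subset of the strict henselization of $V$ at $\gamma$ is connected, so $(R^0j_*\Lambda)_\gamma=\Lambda$. The hypothesis on $P$ makes $H^0(P_\gamma)\to(R^0j_*\Lambda)_\gamma$ injective.

**Proof of (3).** Consider the map $(a,b,c,d)\mapsto(ab,cd,ac,bd)$ from quadruples of monic polynomials to $M$. It is finite and surjective, and its source is smooth. It is universally injective over the locus where $q$ is separable, whose preimage is dense. So the total rank of the stalk of $\mathrm{IC}_M$ at a point is the number of its preimages.

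At $(t^{e_1},\dots,t^{e_4})$ this number is $1+\min e_i$. At the point with all $q_i=t(t-s)$, $s\ne0$, it is $4$.

Suppose that $\phi$ exists, with $\phi(y_0)=(t^2,t^2,t^2,t^2)$. Shrink $Y$ around $y_0$ so that $\operatorname{ord}x_i\le2$ on its image, for all $i$. Then all stalks of $\mathrm{IC}_Y$ have rank at most $3$.

On the other hand, $(Y,y_0)$ and $(M,(t^2,t^2,t^2,t^2))$ are formal models at the same arc. So they become étale-locally isomorphic after multiplication by affine spaces. The points of rank $4$ specialize to $(t^2,t^2,t^2,t^2)$ at $s=0$. Hence every neighbourhood of $y_0$ contains points of rank $4$, a contradiction. ∎
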